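# The Karrass–Solitar theorem and acylindrical hyperbolicity for finitely presented groups with positive first ℓ²-Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Steinberg proved that a subgroup of finite Kurosh rank and infinite index in a non-trivial free product meets some non-trivial normal subgroup trivially. We prove a stronger conclusion, and we prove it also for all finitely generated subgroups of infinite index in any finitely presented group of cost greater than one. No splitting is assumed. In particular, we show that every finitely presented group with positive first ℓ²-Betti number is acylindrically hyperbolic, answering a question of Osin.

## 1. Introduction

### Previous results

Say that a group has the *Karrass–Solitar property* if every finitely generated subgroup of infinite index meets some non-trivial normal subgroup trivially. Karrass and Solitar proved this for free groups [KS1] and conjectured it for non-trivial free products [KS2]. Arzhantseva [Ar] gave a quantitative version for free groups. Steinberg [St] proved the conjecture, more generally for subgroups of finite Kurosh rank. Related results hold in hyperbolic groups, provided the subgroups are quasiconvex [Mi, GSS].

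Non-trivial free products of countable groups, other than the infinite dihedral group, have positive first ℓ²-Betti number $b_1^{(2)}$. The closest known results under hypotheses of this kind are the following.

* If $b_1^{(2)}(G)>0$, a finitely generated subgroup of infinite index contains no infinite normal subgroup of $G$ (Peterson–Thom [PT, Theorem 5.12], extending Gaboriau [Ga]).
* A finitely generated LERF group of positive rank gradient is not a finite product of finitely generated subgroups of infinite index (Shusterman [Sh]).
* A finitely presented group with $b_1^{(2)}>0$ that *maps onto* $\mathbb Z$ is acylindrically hyperbolic (Osin [O1]; see also [MO]).

At the end of [O1], Osin asks whether every finitely presented group with $b_1^{(2)}>0$ is acylindrically hyperbolic. To my knowledge this question has remained open.

### New results

We work with cost, whose definition is recalled in Section 4. For infinite countable $G$ one has $\operatorname{cost}(G)\ge 1+b_1^{(2)}(G)$ [Ga]. Thus $b_1^{(2)}(G)>0$ implies $\operatorname{cost}(G)>1$.

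A subgroup of a finitely generated group has *codimension one* if its Schreier graph has more than one end. Edge groups of non-trivial splittings of finite index subgroups are examples. Given a splitting of $G$, a subgroup is *tame* if it preserves a subtree of the Bass–Serre tree on which it has finitely many orbits of edges. Finitely generated subgroups are tame. So are subgroups of finite Kurosh rank in a free product [St, §2].

**Theorem A.** *Let $H_1,\dots,H_k$ be subgroups of infinite index in a group $G$. Assume one of the following.*

* **(a)** *$G$ is finitely presented, $\operatorname{cost}(G)>1$, and the $H_i$ are finitely generated.*
* **(b)** *$G$ is finitely generated, has a finitely generated subgroup of codimension one, $\operatorname{cost}(G)>1$, and the $H_i$ are finitely generated.*
* **(c)** *$G$, of any cardinality, splits non-trivially over a finite subgroup, and the $H_i$ are tame.*

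*Then:*

1. *There is a non-trivial free normal subgroup $N\lhd G$ such that $G\to G/N$ is injective on the product set $H_1H_2\cdots H_k$.*
2. *If $G$ is not virtually cyclic, which is automatic in (a) and (b), then $G$ has a non-elementary acylindrical action on a hyperbolic space in which every $H_i$ has bounded orbits.*

Steinberg's theorem follows from case (c) with $k=1$ and trivial edge group. The main content is case (a). It applies, for example, to every group of deficiency at least two, since $b_1^{(2)}\ge\operatorname{def}-1$.

**Corollary B.** *Every finitely presented group of cost greater than one is acylindrically hyperbolic. In particular, so is every finitely presented group with $b_1^{(2)}>0$.*

By [DGO], such groups are SQ-universal and contain non-abelian free subgroups. Hence an infinite finitely presented group that is simple, or has no non-abelian free subgroup, has cost one and $b_1^{(2)}=0$.

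**Corollary C.** *Let $G$ be as in (a) or (b). A finitely generated subgroup has finite index if and only if it meets every infinite normal subgroup non-trivially. In particular, $G$ has the Karrass–Solitar property.*

For virtually RFRS (residually finite rationally solvable) groups, there is a converse.

**Corollary D.** *Let $G$ be an infinite, finitely presented, virtually RFRS group whose non-trivial conjugacy classes are infinite. Then $G$ has the Karrass–Solitar property if and only if $b_1^{(2)}(G)>0$.*

In (a), finite presentation cannot be weakened to finite generation, because there are finitely generated simple groups with $b_1^{(2)}>0$ [OT]. Also, Corollary C does not follow from acylindrical hyperbolicity alone. The fibre subgroup of a closed fibred hyperbolic 3-manifold group meets every non-trivial normal subgroup non-trivially.

### Method

Section 2 reduces Theorem A to finding a combinatorial object that we call a barrier. Section 3 builds an invariant measure on walls with connected boundary. Section 4 samples a sparse Poisson process of these walls. Either the sample yields a barrier, or it yields a sparse connected invariant random set, which is impossible when the cost exceeds one.

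Several ideas come from earlier work.

* The metric of Section 2 follows Bowditch's annulus systems [Bo]; compare [Su, PSZ].
* Proposition 2.3 adapts Steinberg's minimal rank argument [St, §3].
* Section 3 combines the Gaussian walls of Robertson–Steger [RS] with Dunwoody's tracks [Du].
* Well-separation is modelled on Genevois's notion for hyperplanes [Ge].
* Sparse connected sets and sprinkling are used to bound cost in [HP, FMW]. Percolation built from measured walls appears in [MR].

## 2. Barriers

In this section $G$ is any group, acting on itself by left multiplication.

A *partial cut* is a pair $c=(c^-,c^+)$ of disjoint non-empty subsets of $G$ with $c^-\cup c^+\ne G$. Its *reverse* is $(c^+,c^-)$. It *separates* $Y$ from $Z$ if $Y\subseteq c^-$ and $Z\subseteq c^+$. A set *traverses* $c$ if it meets both $c^-$ and $c^+$. Two partial cuts $b,c$ *cross* if all four sets $b^\pm\cap c^\pm$ are non-empty.

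Write $b<c$ if $b^+\cup c^-=G$. This implies $b^-\subseteq c^-$ and $c^+\subseteq b^+$. The relation $<$ is a $G$-invariant strict partial order, and reversal reverses it.

**Definition 2.1.** A partial cut $c$ is a *barrier* if:

* **(B1)** no translate of $c$ crosses $c$;
* **(B2)** for all $x,y\in G$, there are only finitely many $f\in G$ such that $fc$ separates $x$ from $y$;
* **(B3)** $c<gc$ for some $g\in G$.

Recall that a loxodromic element $g$ is *WPD* if, for some (equivalently, every) point $o$ and every $K$, there is $m$ such that only finitely many group elements move both $o$ and $g^mo$ by at most $K$.

**Proposition 2.2.** *Let $c$ be a barrier, with $g$ as in (B3). There is a left-invariant Gromov hyperbolic metric $d$ on $G$ with the following properties.*

1. *For all large $R$, the set $X=\{x:d(1,x)\le R\}$ generates $G$, its word metric is bi-Lipschitz equivalent to $d$, and $\operatorname{Cay}(G,X)$ is hyperbolic.*
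2. *The element $g$ is loxodromic and WPD.*
3. *If no left coset of a subgroup $H$ traverses $c$, then $d(1,h)\le1$ for all $h\in H$.*

*Proof.* Let $\mathcal C$ consist of the translates of $c$ and their reverses. No two members of $\mathcal C$ cross. For non-empty $Y,Z\subseteq G$, let $(Y|Z)$ be the largest $n\ge 0$ for which there is a chain $c_1<\dots<c_n$ in $\mathcal C$ whose members all separate $Y$ from $Z$. This number is symmetric in $Y,Z$, and finite by (B2). We abbreviate $(\{x\}|\{y,z\})$ to $(x|yz)$, and so on.

We repeatedly use the following observation.

> $(*)$ Given a chain $c_1<\dots<c_n$ and a point $z$, there is $j\in\{0,\dots,n\}$ such that $z\in c_i^+$ for $i\le j$ and $z\in c_i^-$ for $i\ge j+2$.

Indeed, take the largest $j$ with $z\in c_j^+$, or $j=0$ if there is none.

*Hyperbolicity.* We claim that for all $x,y,z,w$,

$$(x|yz)+(xz|y)-2\ \le\ (x|y)\ \le\ (x|yz)+(xz|y)+1, \tag{1}$$

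$$(x|yz)\ \ge\ \min\{(x|yw),(x|zw)\}-1. \tag{2}$$

The upper bound in (1) follows from $(*)$. For the lower bound, let $a_1<\dots<a_m$ separate $x$ from $\{y,z\}$, and let $b_1<\dots<b_n$ separate $\{x,z\}$ from $y$. We may assume $m,n\ge2$. It suffices to show $a_{m-1}<b_2$. If this fails, choose $t\notin a_{m-1}^+\cup b_2^-$. Then $a_m$ separates $\{x,t\}$ from $\{y,z\}$, while $b_1$ separates $\{x,z\}$ from $\{y,t\}$. So $a_m$ and $b_1$ cross, a contradiction.

For (2), let $n$ be the minimum and suppose $(x|yz)\le n-2$. Take a chain of length $n$ separating $x$ from $\{y,w\}$. By $(*)$, its last member separates $\{x,z\}$ from $\{y,w\}$. Symmetrically, some member of $\mathcal C$ separates $\{x,y\}$ from $\{z,w\}$. These two members cross, a contradiction.

Put $d(x,x)=0$, and $d(x,y)=(x|y)+1$ for $x\ne y$. By the upper bound in (1), this is a left-invariant metric. Write $\approx$ for equality up to an additive error bounded in terms of $c$ alone. By (1), the Gromov product satisfies
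$$\langle y,z\rangle_x=\tfrac12\big(d(x,y)+d(x,z)-d(y,z)\big)\approx(x|yz).$$
So (2) shows that $d$ is hyperbolic.

*Property 1.* Fix $u\in c^-$ and $v\in c^+$, and put $D=(u|v)$. Let $x\ne y$, and let $c_1<\dots<c_n$ separate $x$ from $y$, with $n=(x|y)$. By translating, and reversing if necessary, choose $u_i\in c_i^-$ and $v_i\in c_i^+$ with $(u_i|v_i)=D$.

We have $(u_i|xy)\le D+1$. Otherwise $(*)$ gives a member of $\mathcal C$ separating $\{u_i,v_i\}$ from $\{x,y\}$, and this member crosses $c_i$. Hence $d(x,u_i)+d(u_i,y)\approx n$. On the other hand, $(x|v_i)\ge i$, $(u_i|y)\ge n-i+1$ and $d(u_i,v_i)=D+1$. Therefore
$$d(x,u_i)\approx i,\qquad d(u_i,y)\approx n-i,\qquad \langle u_i,y\rangle_x\approx i.$$
These estimates also hold for $u_0=x$ and $u_{n+1}=y$. By hyperbolicity, $\langle u_i,u_{i+1}\rangle_x$ is at least $i$ minus a constant. Thus $d(u_i,u_{i+1})\le R_0$, where $R_0$ depends only on $c$.

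So $x$ and $y$ are joined by $n+1=d(x,y)$ steps of size at most $R_0$. For $R\ge R_0$, the set $X$ therefore generates $G$, and $d_X\le d\le R\,d_X$. The space $(G,d)$ embeds isometrically in a geodesic hyperbolic space [BS, Theorem 4.1]. The geodesic space $\operatorname{Cay}(G,X)$ embeds quasi-isometrically in that space, so it is hyperbolic [BH, III.H.1.9].

*Property 2.* Choose $o\notin c^-\cup c^+$. The partial cuts $g^ic$, $i\in\mathbb Z$, form a chain. The point $g^no$ lies in $(g^ic)^+$ for $i<n$ and in $(g^ic)^-$ for $i>n$.

Let $n\ge1$. If $w\notin c^+$, the chain $gc<\dots<g^{n-1}c$ separates $w$ from $g^no$, so $d(w,g^no)\ge n$. Similarly, $w\notin c^-$ implies $d(w,g^{-n}o)\ge n$. Taking $w=o$ shows that $g$ is loxodromic.

Suppose that $n>K$ and that $f$ moves both $g^{-n}o$ and $g^no$ by at most $K$. Then $f^{-1}g^{-n}o\in c^-$ and $f^{-1}g^no\in c^+$. By (B2), there are finitely many such $f$. Conjugating by $g^n$ gives the WPD condition at $o$ with $m=2n$.

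*Property 3.* If $fc$ or its reverse separates $1$ from $h\in H$, then $f^{-1}H$ traverses $c$. So $(1|h)=0$. ∎

**Proposition 2.3.** *Let $H_1,\dots,H_k$ have infinite index in $G$. Suppose that some barrier is traversed by only finitely many left cosets of each $H_i$. Then some barrier is traversed by no left coset of any $H_i$.*

*Proof.* Let $c=(U,V)$ be the given barrier, and keep the notation $d,g,o$ of the preceding proof. The set $P=\{f:c<fc\}$ is a subsemigroup containing $g$. We first show that $[G:\langle P\rangle]\le2$.

Let $g^\pm=\lim g^{\pm n}o$. These are distinct points of the Gromov boundary of $(G,d)$. Let $x\notin\langle P\rangle$. For every $n\ge1$ we have $g^nxg^n\notin P$, so there is
$$w_n\notin g^{-n}V\cup xg^nU.$$
The chain $g^{-n+1}c<\dots<g^{-1}c$ separates $\{w_n,g^{-n}o\}$ from $o$. Hence $\langle w_n,g^{-n}o\rangle_o\to\infty$ and $w_n\to g^-$. Likewise, $gc<\dots<g^{n-1}c$ separates $o$ from $\{x^{-1}w_n,g^no\}$, so $x^{-1}w_n\to g^+$. Thus $xg^+=g^-$ for every $x\notin\langle P\rangle$. If $x,y\notin\langle P\rangle$, then $x^{-1}y$ fixes $g^+$ and so lies in $\langle P\rangle$. This proves the bound on the index.

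For $f\in P$ we have $U\subseteq fU$ and $fV\subseteq V$. So $c_f=(U,fV)$ inherits (B1) and (B2) from $c$. It satisfies (B3) because $fV\cup f^2U=G$, that is, $c_f<f^2c_f$.

Let $\mathcal T(f)\subseteq\bigsqcup_iG/H_i$ be the finite set of cosets traversing $c_f$. The same inclusions give
$$\mathcal T(ff')\subseteq\mathcal T(f)\cap f\,\mathcal T(f')\qquad(f,f'\in P).$$
Choose $f\in P$ minimizing $|\mathcal T(f)|$. For $h\in P\cup\{1\}$ we get
$$\mathcal T(fhf)\subseteq\mathcal T(f)\cap fh\,\mathcal T(f).$$
Minimality forces $fh\,\mathcal T(f)=\mathcal T(f)$. Taking $h=1$ shows that $f$ preserves $\mathcal T(f)$, and then so does every $h\in P$. Thus a subgroup of finite index preserves the finite set $\mathcal T(f)$. All $G$-orbits in $\bigsqcup_iG/H_i$ are infinite, so $\mathcal T(f)=\emptyset$. ∎

## 3. Wall measures

In Sections 3 and 4, $G$ is infinite and finitely generated. Let $\Gamma$ be its Cayley graph for a finite symmetric generating set $S$. A subset of $G$ is *connected* if it induces a connected subgraph of $\Gamma$. If a connected set $Q$ contains $1$ and a generating set of a subgroup $H$, then $HQ$ is connected.

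Let $\Omega=2^G\setminus\{\emptyset,G\}$, a standard Borel $G$-space. For $A\in\Omega$, let $\partial A$ be the set of edges joining $A$ to its complement $A^c$. Given an integer $r\ge0$, the *carrier* $C(A)=C(A^c)$ is the set of vertices within distance $r$ of an endpoint of an edge of $\partial A$. Let $\Omega_r$ be the Borel set of those $A$ whose carrier is connected.

**Lemma 3.1.** *Let $A,B\in\Omega_r$.*

1. *A connected set meeting both $A$ and $A^c$ meets $C(A)$.*
2. *If $C(A)\cap C(B)=\emptyset$, then one of $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$ is empty.*

*Proof.* Part 1 is clear. For part 2, by part 1 we may pass to complements so that $C(B)\subseteq A$ and $C(A)\subseteq B$. Suppose $x\in A^c\cap B^c$. A shortest path from $x$ to $C(A)\cup C(B)$ uses no edge of $\partial A\cup\partial B$. It therefore ends in $A^c\cap B^c$, which is impossible. ∎

A *wall measure* is a $G$-invariant Borel measure $\nu$ on some $\Omega_r$ such that
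$$\|\nu\|:=\nu\{A:1\in C(A)\}<\infty.$$
Such a measure is σ-finite. It defines a left-invariant pseudometric
$$d_\nu(x,y)=\nu\{A: A\text{ contains exactly one of }x,y\},$$
and $d_\nu(x,y)\le\|\nu\|$ for adjacent $x,y$. Call $\nu$ *unbounded* if $d_\nu$ is unbounded.

**Lemma 3.2.** *In cases (a) and (b) of Theorem A, $G$ has an unbounded wall measure.*

*Proof.* **(a)** Infinite groups with property (T) have cost one [HP], so $G$ does not have (T). By the Delorme–Guichardet theorem [BHV, Theorem 2.12.4], $G$ acts isometrically on a real Hilbert space with an unbounded orbit $b(x)=x\cdot0$.

Let $(\xi_x)_{x\in G}$ be the centred Gaussian process with covariances $\langle b(x),b(y)\rangle$. The joint law of the increments $\xi_x-\xi_y$ is determined by the distances $\|b(x)-b(y)\|$, so it is $G$-invariant. Push the product of the law of $\xi$ and Lebesgue measure on $\mathbb R$ forward under
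$$(\xi,t)\mapsto\{x:\xi_x>t\},$$
and restrict to $\Omega$. The resulting measure $\mu$ depends only on the law of the increments, so it is invariant. Defining $d_\mu$ as above, we have
$$d_\mu(x,y)=\mathbb E|\xi_x-\xi_y|=\sqrt{2/\pi}\;\|b(x)-b(y)\|.$$
This is finite and unbounded.

It remains to make the carriers connected. Fix a finite presentation on $S$ with relators of length at most $r$. For $A\in\Omega$, consider the equivalence relation on $\partial A$ generated by lying on a common relator loop. Call its classes the *tracks* of $A$.

Let $\tau$ be a track. Every relator loop crosses $\partial A$ an even number of times, and either all or none of these crossings belong to $\tau$. Relator loops generate the cycle space of $\Gamma$ modulo $2$, so every closed path crosses $\tau$ an even number of times. Hence $\tau=\partial B$ for some $B\in\Omega$, unique up to complement. Every relator loop containing an edge of $\tau$ lies in $C(B)$. These loops connect all the edges of $\tau$, so $B\in\Omega_r$.

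Define an invariant measure on $\Omega_r$ by
$$\nu=\frac12\int\ \sum_{B:\ \partial B\text{ is a track of }A}\delta_B\ \,d\mu(A).$$
For every edge $e$ we have $\nu\{B:e\in\partial B\}=\mu\{A:e\in\partial A\}<\infty$. Thus $\|\nu\|<\infty$. A path crossing $\partial A$ an odd number of times crosses some track of $A$ an odd number of times. Thus $d_\nu\ge d_\mu$.

**(b)** Let $L$ be finitely generated of codimension one. There is a set $A=LA$ such that $\partial A$ consists of finitely many $L$-orbits, while $L\backslash A$ and $L\backslash A^c$ are infinite. For large $r$ we have $C(A)=LQ$, where $Q$ is a finite connected set containing $1$ and generators of $L$. So $A\in\Omega_r$.

Put $\nu=\sum_{xL\in G/L}\delta_{xA}$. Then
$$\|\nu\|=|L\backslash C(A)|<\infty,\qquad d_\nu(1,y)=|L\backslash(A\,\triangle\, Ay^{-1})|.$$
If $d_\nu$ were bounded, the right action of $G$ on the affine Hilbert space $\mathbf 1_{L\backslash A}+\ell^2(L\backslash G)$ would have a bounded orbit, and hence a fixed point. A fixed point is a constant function. This affine space contains no constant function, since $L\backslash A$ and its complement are infinite. ∎

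**Lemma 3.3.** *Suppose $G$ has an unbounded wall measure. For every $0<\varepsilon\le1$ and $n\ge2$, there are an ergodic wall measure $\nu$ with $\|\nu\|=\varepsilon$ and points $x_1,\dots,x_n$ such that $d_\nu(x_i,x_j)\ge\log n$ for $i\ne j$.*

*Proof.* Put $\ell=1+\log n$ and $M=n\ell/\varepsilon$. Let $\mu$ be an unbounded wall measure, and choose $y$ with $d_\mu(1,y)>M\|\mu\|$. By ergodic decomposition for σ-finite invariant measures [GS], $\mu$ is an integral of ergodic invariant measures. Both sides of the inequality are finite integrals of the corresponding quantities for the components. So some component $\nu$ satisfies $\|\nu\|<\infty$ and $d_\nu(1,y)>M\|\nu\|$. This forces $\|\nu\|>0$.

Rescale $\nu$ so that $\|\nu\|=\varepsilon$. Then $d_\nu(1,y)>n\ell$. Along a path from $1$ to $y$, the function $d_\nu(1,\cdot)$ changes by at most $1$ at each step. Choose $x_j$ on this path with $j\ell\le d_\nu(1,x_j)\le j\ell+1$. The triangle inequality finishes the proof. ∎

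## 4. Cost greater than one gives a barrier

The cost of $G$ equals the infimum of $\frac12\mathbb E[\deg(1)]$ over all random connected graphs with vertex set $G$ and $G$-invariant law [KM, Proposition 29.5]. In this section it enters only through the following standard lemma; compare [HP].

**Lemma 4.1.** *If $\operatorname{cost}(G)>1$, there is $p\in(0,1]$ such that $\mathbb P(1\in Y)\ge p$ for every invariant random subset $Y\subseteq G$ that is almost surely non-empty and connected.*

*Proof.* Take all edges of $\Gamma$ inside $Y$. From each $x\notin Y$, add one edge to a uniformly chosen neighbour closer to $Y$. The resulting graph is connected, spanning and invariant. By invariance, the expected number of added edges directed into $1$ equals the expected number directed out of $1$, which is at most one. Hence
$$\operatorname{cost}(G)\le1+\tfrac12|S|\,\mathbb P(1\in Y).\qquad∎$$

**Theorem 4.2.** *Suppose that $\operatorname{cost}(G)>1$ and that $G$ has an unbounded wall measure. Let $H_1,\dots,H_k$ be finitely generated subgroups. Then there is a barrier traversed by only finitely many left cosets of each $H_i$.*

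*Proof.* Take $p$ from Lemma 4.1. Put $\varepsilon=p/8$, and fix an integer $n>8/p^2$. Take $\nu$ and $x_1,\dots,x_n$ from Lemma 3.3.

Say that $A$ *splits* a set $U$ if $U$ meets both $A$ and $A^c$. Call disjoint sets $U,V\subseteq G$ *well separated* if:

* **(W1)** $\nu\{A:A\text{ splits both }U\text{ and }V\}<\infty$;
* **(W2)** $Us\cap V$ is finite for every $s\in G$;
* **(W3)** only finitely many left cosets of each $H_i$ meet both $U$ and $V$.

These conditions pass to subsets of $U$ and $V$. They define a Borel set of pairs.

**Step 1: a sparse random set.**

For each $s\in G$, choose a finite connected set $F_s$ containing $1$ and $s$. For each $i$, choose a finite connected set $Q_i$ containing $1$ and generators of $H_i$. Choose numbers $q_s,q\in(0,1)$ with
$$\sum_{s\in G}q_s|F_s|\le\varepsilon,\qquad q\sum_i|Q_i|\le\varepsilon.$$

Let $\Pi,\Pi'$ be Poisson processes on $\Omega_r$ with intensity $\nu$. We ignore multiplicities and view them as countable sets. Let $\omega\subseteq G$ be the union of the following connected sets, with all random choices independent:

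* the carriers $C(A)$ for $A\in\Pi\cup\Pi'$;
* the sets $xF_s$, where each pair $(x,s)\in G\times G$ is selected with probability $q_s$;
* the sets $xH_iQ_i$, where each coset $xH_i$ is selected with probability $q$.

The law of $(\Pi,\omega)$ is invariant. A union bound gives
$$\mathbb P(1\in\omega)\le4\varepsilon=p/2. \tag{3}$$

Call the connected components of $\omega$ *clusters*. Call the members of $\Sigma=\{A,A^c:A\in\Pi\}$ *sides*. For a side $A$, let $K(A)=K(A^c)$ be the cluster containing $C(A)$.

**Step 2: almost surely, any two disjoint sides $U,V$ with $K(U)\ne K(V)$ are well separated.**

Condition on $\Pi$. There are countably many pairs of sides. So it suffices to fix disjoint sides $U,V$ that are not well separated, and to show that $K(U)=K(V)$ almost surely.

If (W1) fails, then almost surely some $A\in\Pi'$ splits both $U$ and $V$. Since $V\subseteq U^c$, it splits both $U$ and $U^c$. By Lemma 3.1(2), $C(A)$ meets $C(U)$. Similarly it meets $C(V)$.

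If (W2) fails for $s$, then infinitely many $x\in U$ have $xs\in V$. Almost surely one of these pairs $(x,s)$ is selected. By Lemma 3.1(1), $xF_s$ then meets both $C(U)$ and $C(V)$.

If (W3) fails, then almost surely some coset $xH_i$ meeting both $U$ and $V$ is selected. Again, $xH_iQ_i$ meets both carriers.

In each case $K(U)=K(V)$.

**Step 3: long chains of sides exist.**

For sides $A,B$, write $A\succ B$ if $A\supseteq B$ and $K(A)\ne K(B)$. This is equivalent to $B^c\succ A^c$.

The relation is transitive. Indeed, suppose $A\succ B\succ D$ and $K(A)=K(D)$. This cluster meets $A^c\subseteq B^c$ and $D\subseteq B$. So it meets $C(B)$ and equals $K(B)$, a contradiction.

We claim that, with positive probability, there is a $\succ$-chain of nine sides. Suppose that almost surely there is none. We will construct a random set contradicting Lemma 4.1.

Let $h(A)\le8$ be the largest number of terms in a descending chain starting at $A$. Then $A\succ B$ implies $h(A)>h(B)$. Call $A$ *small* if $h(A)\le h(A^c)$. At least one of $A,A^c$ is small.

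Two small sides $A,B$ with $K(A)\ne K(B)$ are disjoint, or one contains the other. By Lemma 3.1(2), the only alternative is $A^c\cap B^c=\emptyset$. That would give $A\succ B^c$ and $B\succ A^c$, and hence the contradiction
$$h(A)>h(B^c)\ge h(B)>h(A^c)\ge h(A).$$

Call a small side $A$ *maximal* if no small side $B$ satisfies $B\succ A$. Since chains have bounded length, every small side is contained in a maximal one. By the preceding paragraph, two maximal sides that intersect have the same cluster.

Let $Z$ be the set of vertices lying in no small side. We can therefore define, without ambiguity,
$$\pi(x)=\begin{cases}\{x\}&\text{if }x\in Z,\\ K(A)&\text{if }x\text{ lies in the maximal side }A.\end{cases}$$
Each $\pi(x)$ is non-empty and connected. Put $Y=\bigcup_{x\in G}\pi(x)$. This is a non-empty invariant random set contained in $Z\cup\omega$.

To show that $Y$ is connected, it suffices to show that $\pi(x)\cup\pi(y)$ is connected for adjacent $x,y$. This is clear if both lie in $Z$, or if both lie in one maximal side. Otherwise we may assume that $x$ lies in a maximal side $A$, and that no maximal side contains both points. Then the edge $\{x,y\}$ belongs to $\partial A$, so $x,y\in\pi(x)$.

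* If $y\in Z$, then $\pi(y)\subseteq\pi(x)$.
* If $y$ lies in a maximal side $B$, then the edge also belongs to $\partial B$, so $\pi(y)=\pi(x)$.

Thus $Y$ is connected.

Finally, we bound $z=\mathbb P(1\in Z)$. If some $A\in\Pi$ contains exactly one of $x,y$, then one of these two points lies in a small side. Hence, for $i\ne j$,
$$\mathbb P(x_i,x_j\in Z)\le e^{-d_\nu(x_i,x_j)}\le1/n.$$
By invariance and the Cauchy–Schwarz inequality,
$$(nz)^2\le\mathbb E\Big[\Big(\sum_{j=1}^n\mathbf 1_Z(x_j)\Big)^2\Big]\le 2n.$$
So $z\le\sqrt{2/n}<p/2$. Together with (3), this gives $\mathbb P(1\in Y)<p$, contradicting Lemma 4.1. The claim follows.

**Step 4: the barrier.**

In a chain of nine sides, either five belong to $\Pi$, or five have complements in $\Pi$. In the second case, take complements and reverse the order. By Steps 2 and 3, with positive probability $\Pi$ contains the entries of a tuple from the Borel set
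$$\mathcal E=\{(A_1,\dots,A_5):A_1\supsetneq\dots\supsetneq A_5,\text{ and }A_2^c,\,A_4\text{ are well separated}\}.$$
The fifth factorial moment measure of a Poisson process with intensity $\nu$ is $\nu^{\otimes5}$ [LP, Chapter 4]. Hence $\nu^{\otimes5}(\mathcal E)>0$.

By Fubini's theorem, there are $B\supsetneq B'$ in $\Omega_r$ such that $B^c,B'$ are well separated and each of
$$\{A:A\supseteq B\},\qquad\{A:B\supsetneq A\supsetneq B'\},\qquad\{A:A\subseteq B'\}$$
has positive measure. By ergodicity, some translate of the first set meets the third. That is, there are $g\in G$ and $A\supseteq B$ with $gA\subseteq B'$. In particular, $gB\subseteq B'\subsetneq B$.

Put
$$\alpha=\nu\{A:B\supsetneq A\supsetneq gB\}>0,\qquad \lambda=\nu\{A:A\text{ splits both }B^c\text{ and }B'\}<\infty.$$
Choose $m\ge1$ with $m\alpha>\lambda$, and define
$$c=(U,V)=(B^c,\ g^mB).$$
This is a partial cut. Since $V\subseteq B'$, the sets $U,V$ are well separated. By (W3), only finitely many cosets of each $H_i$ traverse $c$. It remains to check that $c$ is a barrier.

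*(B1).* Let $\mathcal A=\{A:B\supseteq A\supseteq g^mB\}$. It contains the pairwise disjoint sets $\{A:g^iB\supsetneq A\supsetneq g^{i+1}B\}$ for $0\le i<m$. So $\nu(\mathcal A)\ge m\alpha$. Suppose that $fc$ crosses $c$. Every member of $f\mathcal A$ contains $fV$ and is disjoint from $fU$, so it splits both $U$ and $V$. Hence $m\alpha\le\nu(f\mathcal A)\le\lambda$, a contradiction.

*(B2).* If $x\in fU$ and $y\in fV$, then $f^{-1}y\in Ux^{-1}y\cap V$. This set is finite by (W2).

*(B3).* We have $V\cup g^mU=G$, so $c<g^mc$. ∎

## 5. Proofs of the main results

We use the following published facts. Suppose that $X$ generates $G$, that $\operatorname{Cay}(G,X)$ is hyperbolic, and that $g$ is a loxodromic WPD element for the action on this graph.

* **(F1)** The element $g$ lies in a unique maximal virtually cyclic subgroup $E$ [DGO, Lemma 6.5]. This subgroup is hyperbolically embedded in $G$ with respect to $X$ ([AMS, Corollary 3.11]; see also [Hu, §3]).
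* **(F2)** There is a finite set $F\subseteq E\setminus\{1\}$ with the following property. If $M\lhd E$ is disjoint from $F$, then its normal closure $N$ in $G$ is a free product of conjugates of $M$, and $G\to G/N$ is injective on $X$ [DGO, Theorem 7.15].
* **(F3)** If $E\ne G$, there is $X'\supseteq X$ such that $\operatorname{Cay}(G,X'\sqcup E)$ is hyperbolic and the action of $G$ on it is acylindrical and non-elementary [O2, Theorem 5.4 and Lemma 5.12].

### Proof of Theorem A

We first find a barrier traversed by only finitely many left cosets of each $H_i$. In cases (a) and (b), Lemma 3.2 and Theorem 4.2 provide one.

In case (c), let $T$ be the Bass–Serre tree, and let $g\in G$ act hyperbolically on it. Choose an edge $e$ and a vertex $v$ on the axis of $g$. Let $T^+$ be the half-tree bounded by $e$ with $gT^+\subsetneq T^+$. Put
$$A=\{x\in G:xv\in T^+\},\qquad c=(A^c,\,gA).$$
Each of $A^c$, $A\setminus gA$ and $gA$ contains a power of $g$. So $c$ is a partial cut, and $c<gc$. Two edges of a tree never give crossing partitions, so (B1) holds. If $fc$ separates $x$ from $y$, then $fe$ lies on the segment $[xv,yv]$. Since the stabilizer $G_e$ is finite, (B2) holds.

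Let $T_i$ be an $H_i$-invariant subtree with finitely many orbits of edges. By adding the orbit of one segment, we may assume $v\in T_i$. If $xH_i$ traverses $c$, then $xT_i$ has vertices on both sides of $e$, so $x^{-1}e$ is an edge of $T_i$. Thus $x^{-1}$ lies in one of finitely many double cosets $H_iyG_e$. Since $G_e$ is finite, only finitely many cosets $xH_i$ traverse $c$.

In all three cases, Proposition 2.3 now gives a barrier traversed by no left coset of any $H_i$. Apply Proposition 2.2 to it with a large $R\ge k$. We obtain a generating set
$$X\supseteq H_1H_2\cdots H_k$$
such that $\operatorname{Cay}(G,X)$ is hyperbolic and $G$ has a loxodromic WPD element for this action.

Let $E$ and $F$ be as in (F1) and (F2). The infinite virtually cyclic group $E$ has an infinite cyclic normal subgroup $M$ disjoint from $F$. By (F2), its normal closure $N$ in $G$ is a non-trivial free group, and $G\to G/N$ is injective on $X$. This proves conclusion 1.

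If $G$ is not virtually cyclic, then $E\ne G$. Since $H_i\subseteq X\subseteq X'$, fact (F3) proves conclusion 2. Virtually cyclic groups have cost at most one, so they do not occur in cases (a) and (b). ∎

### Proofs of the corollaries

*Corollary B.* Apply Theorem A(a) with $k=1$ and $H_1=\{1\}$. ∎

*Corollary C.* A subgroup of finite index meets every infinite subgroup non-trivially. Conversely, let $H$ be finitely generated of infinite index. Theorem A gives a non-trivial free, hence infinite, normal subgroup $N$ with $H\cap N=\{1\}$. ∎

*Corollary D.* If $b_1^{(2)}(G)>0$, apply Corollary C. If $b_1^{(2)}(G)=0$, Kielak's theorem [Ki] gives a finite index subgroup $G_0$ and an epimorphism $G_0\to\mathbb Z$ with finitely generated kernel $H$. This kernel has infinite index in $G$.

Suppose that $N\lhd G$ is non-trivial and $N\cap H=\{1\}$. Then $N\cap G_0$ embeds in $\mathbb Z$. So $N$ is finite or has a characteristic infinite cyclic subgroup. In either case $G$ has a non-trivial finite conjugacy class, a contradiction. Hence $G$ does not have the Karrass–Solitar property. ∎
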